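\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\def\R{\mathbb R}
\def\p{\partial}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\e{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\pair}[1]{\langle #1\rangle}

\title[Gel'fand's problem with data at one point]{Gel'fand's inverse problem with data at one point or on a set of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gel'fand's problem of recovering a Riemannian manifold from waves is studied when the observation set is not open. We show that the Taylor series of the wave kernel at a single interior or boundary point, known for times $|t|<2T$, determines the ball of radius $T$ around that point. We also show that a complete manifold with Lipschitz metric and density is determined by its heat kernel on any set of positive measure, in the interior or on the boundary. No condition on curvature or geodesics is imposed. Examples show that no finite order of the Taylor series suffices in all dimensions, and that Lipschitz continuity cannot be weakened to H\"older continuity.
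\end{abstract}

\maketitle

\section{Introduction}

We study the inverse problem for the wave equation
$$
(\p_t^2-\Delta_g)u(t,x)=0
$$
on an unknown Riemannian manifold $(M,g)$, and ask how small the set can be on which the waves are produced and recorded. Our tool is the Boundary Control method \cite{Bel,BK,Tat}.

In one space dimension a single point is enough. Korpela, Lassas and Oksanen \cite{KLO} recover a wave speed on the half-line from data at the origin, in three steps. The data give inner products of waves. A regularized control problem turns these into the volume $V(r)$ of the ball of radius $r$. Differentiation in $r$ then gives the speed.

In higher dimensions, the uniqueness theorems for general metrics that we know of require data on an open subset of the manifold or of a hypersurface. The reason is that points of $M$ are located by intersecting balls with many different centres. One observation point gives only concentric balls, and their volumes do not determine the metric.

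The new observation of this paper is that concentric balls suffice, if norms on them are computed for all waves rather than for the constant function alone. Two manifolds with the same data are then related by a unitary operator which acts separately on each geodesic sphere. We show that this action does not depend on the radius, so it can be identified at the centre. This solves Gel'fand's problem for smooth metrics with data at one point.

For a rough metric there is no Taylor series, and we use a set of positive measure instead. We prove uniqueness for Lipschitz metrics and densities. To our knowledge this regularity is new even for data on the whole boundary. Both results concern uniqueness only, and we give no stability estimates.

\section{Uniqueness from small observation sets}

\subsection{The direct problem}

Let $M$ be a connected smooth manifold of dimension $n\ge2$ with smooth, possibly empty, boundary. Let $g$ be a locally Lipschitz Riemannian metric whose distance $d$ is complete. Let $\mu=\varrho\,dV_g$, where $\varrho$ is positive and locally Lipschitz. We call $(M,g,\mu)$ a \emph{Lipschitz medium}, and a \emph{smooth medium} if $g$ is smooth and $\varrho=1$. All functions are real valued.

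Let $A=-\Delta$ be the self-adjoint operator on $L^2(M,\mu)$ defined by the form
$$
\mathcal E(u,v)=\int_M\pair{\nabla u,\nabla v}_g\,d\mu,\qquad u,v\in H^1(M).
$$
Thus the Neumann condition holds on $\p M$. For $0<r\le\infty$, let $\F_r$ be the set of even functions in $C_0^\infty(-r,r)$. We write
\begin{equation}\label{Kf}
C(t)=\cos(t\sqrt A),\qquad K_f=\int_\R f(t)C(t)\,dt=\hat f(\sqrt A),\quad f\in\F_\infty.
\end{equation}
The kernel $K_f(x,y)$ is continuous, and it is smooth in a smooth medium.

These kernels encode the usual forms of the data. Since
$$
K_f=-2\int_0^\infty f'(t)\frac{\sin(t\sqrt A)}{\sqrt A}\,dt,
$$
the Neumann-to-Dirichlet map on $(0,2T)\times\Gamma$ determines $K_f$ on $\Gamma\times\Gamma$ for $f\in\F_{2T}$. The heat kernel $H(t,x,y)$ and $K_f(x,y)$ are transforms of the same spectral measure, so knowing the former for all $t>0$ is equivalent to knowing the latter for all $f$. If $M$ is compact, with eigenvalues $\lambda_j$ and orthonormal eigenfunctions $\varphi_j$, then
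$$
K_f(x,y)=\sum_j\hat f(\lambda_j^{1/2})\varphi_j(x)\varphi_j(y).
$$

\subsection{Uniqueness theorems}

We compare two media $M_1$ and $M_2$ of dimension $n$. The symbol $S_i$ denotes either the interior of $M_i$ for both $i$, or $\p M_i$ for both $i$. Measure on $S_i$ means volume in the first case and area in the second.

\subsubsection{Data at a single point}

Fix points $p_i\in S_i$ and arbitrary local coordinates of $S_i$ centred at $p_i$. Nothing is assumed about the metrics in these coordinates.

\begin{theorem}\label{thm1}
Let $M_1$ and $M_2$ be smooth media and let $0<T\le\infty$. Suppose that the restrictions of the kernels to $S_i\times S_i$ satisfy
\begin{equation}\label{data1}
\p_x^\alpha\p_y^\beta K^{(1)}_f(0,0)=\p_x^\alpha\p_y^\beta K^{(2)}_f(0,0)
\end{equation}
for all multi-indices $\alpha,\beta$ and all $f\in\F_{2T}$. Then there is a Riemannian isometry of the ball $B(p_1,T)$ onto $B(p_2,T)$ that takes $p_1$ to $p_2$.
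\end{theorem}

The radius $T$ is optimal by finite speed of propagation. Taking $T=\infty$, we see that a compact manifold with boundary is determined by its Neumann eigenvalues and the Taylor series, at one point, of the boundary values of its eigenfunctions.

Point sensors along one convergent sequence also suffice. Indeed, if every unit vector is a limit point of the unit vectors $\theta_k$, then a smooth function vanishing at the points $2^{-k}\theta_k$ has zero Taylor series at the origin.

\subsubsection{Data on a set of positive measure}

\begin{theorem}\label{thm2}
Let $M_1$ and $M_2$ be Lipschitz media. Let $E_i\subset S_i$ be sets of positive measure and let $\phi:E_1\to E_2$ be a bi-Lipschitz bijection. Suppose that
\begin{equation}\label{data2}
H_1(t,x,y)=H_2(t,\phi(x),\phi(y)),\qquad t>0,\quad x,y\in E_1.
\end{equation}
Then $\phi$ extends to a distance preserving bijection $\Psi:M_1\to M_2$ with $\Psi_*\mu_1=\mu_2$.
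\end{theorem}

Both theorems are proved in Section \ref{proofs}, and their hypotheses are tested in Section \ref{examples}. The proof of Theorem \ref{thm1} has the following steps.

\begin{enumerate}
\item The data give the inner products of the waves sent from $p_i$, see \eqref{blago}. Matching these waves defines a unitary operator $U$.
\item By unique continuation, $U$ preserves the balls centred at $p_i$, see Proposition \ref{propU}.
\item Commuting $\Delta$ with the radius shows that $U$ acts in the same way on all small spheres, see \eqref{radial}.
\item Letting the radius tend to zero shows that $U$ comes from an isometry on an open set, see Proposition \ref{proplocal}.
\item Equality of Taylor series is a closed condition, so this isometry extends to the whole ball.
\end{enumerate}

\subsection{Previous literature}

The one-dimensional theory goes back to Gel'fand, Levitan, Krein and Marchenko, and its time-domain form to Blagove\v s\v censki\u\i; see \cite{KKL} for the history. Belishev \cite{Bel} introduced the Boundary Control method. Belishev and Kurylev \cite{BK} used it to solve Gel'fand's problem on compact manifolds, with the necessary unique continuation theorem supplied by Tataru \cite{Tat}.

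Data on an open part of the boundary were treated by Katchalov and Kurylev \cite{KK}. Closed manifolds were treated in \cite{KrKL}, and complete manifolds with data on an open set in \cite{HLOS}. For sources and receivers on different open sets, uniqueness holds under spectral conditions and can fail without them \cite{LO,Yli}.

Concerning regularity, Anderson, Katsuda, Kurylev, Lassas and Taylor \cite{AKKLT} proved uniqueness from the whole boundary for metrics in the Zygmund class $C^2_*$. Honda and Lu \cite{HL} recently proved uniqueness from an open set for spaces with a synthetic lower Ricci bound, under a smoothness assumption on the regular set. Geodesics do not branch in either setting, while they may branch for a Lipschitz metric. The spaces in \cite{HL} can have singular points, so Theorem \ref{thm2} does not contain that result.

Several ingredients below are due to others. Strong unique continuation for waves was proved by Lebeau \cite{Leb} and, for Lipschitz coefficients, by Vessella \cite{Ves}; see also \cite{SV} for boundary points. The passage from a density point to vanishing of infinite order adapts de Figueiredo and Gossez \cite{FG}. The chord argument in Lemma \ref{lemcoord} is of the kind used in \cite{CH,LY}. A single family of parallel hypersurfaces, starting from an open piece of the boundary, appears in Belishev's amplitude formula \cite{Bel97} and in Eskin's local step \cite{Esk}. Our continuation by Taylor series resembles the argument of Lassas and Uhlmann \cite{LU} for analytic metrics.

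\subsection{Notations}

Balls $B(q,r)$ are open, and their closures are compact by completeness. We regard $L^2(Z)$, $Z\subset M$, as a subspace of $L^2(M)$. Finite speed of propagation means that $C(t)u=0$ on $B(q,r-|t|)$ whenever $u=0$ on $B(q,r)$.

We set $\D=\bigcap_kD(A^k)$. The operator $K_f$ maps $L^2(M)$ into $\D$. We write $f\to\delta$ when $f\ge0$, $\int f=1$ and the support of $f$ shrinks to $0$. In this limit $K_fu\to u$ in $L^2$, and in $\D$ if $u\in\D$.

A \emph{wave} on an open interval $I$ is a function $w\in C^\infty(I;H^1_{loc}(M))$ such that
$$
\pair{\p_t^2w(t),v}+\mathcal E(w(t),v)=0
$$
for all smooth compactly supported $v$, which need not vanish on $\p M$. An example is $C(t)u$ with $u\in\D$. A wave is \emph{flat} at $q$ if $\norm{w(t)}_{L^2(B(q,s))}=O(s^N)$ as $s\to0$ for every $N$, locally uniformly in $t\in I$.

Near a boundary point, waves can be reflected as in \cite{AE}. Let $\nu(y')$ be the inward unit normal in a half-space chart, and let $\eta\in C_0^\infty(\R^{n-1})$ have integral one. The map
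$$
y\mapsto(y',0)+y^n\int\nu(y'-y^nz)\eta(z)\,dz
$$
is a local $C^{1,1}$ change of coordinates, after which $g_{jn}=0$ on the boundary for $j<n$. The reflected metric is therefore Lipschitz, and the even extension of a wave is a wave. Elliptic regularity now shows that waves are smooth in $t$ with values in $H^2_{loc}$, and that waves and elements of $\D$ are continuous up to the boundary.

\subsection{The proofs of the main results}\label{proofs}

We use two published theorems.

\begin{theoremA}[\cite{Leb,Ves}]
Let a positive function $\sigma$ and a positive definite symmetric matrix $a$ be Lipschitz near $0\in\R^n$. Let $w\in C^\infty(I;H^2)$ solve $\sigma\p_t^2w=\operatorname{div}(a\nabla w)$ there. If
$$
\sup_{t\in I}\norm{w(t)}_{L^2(|x|<s)}=O(s^N)\quad\text{for every }N,
$$
then $w=0$ near $I\times\{0\}$.
\end{theoremA}

The second is Tataru's theorem in the quantitative form of Bosi, Kurylev and Lassas. We state the local case of \cite[Theorem 1.2]{BKL}; see also \cite[Section 2.2]{BILL}.

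\begin{theoremB}
Let $\psi$ be smooth near $z_0\in\R^{1+n}$, with $\psi(z_0)=0$. Let $g$ range over smooth time-independent metrics that are uniformly positive, bounded in $C^1$, and satisfy $|d_x\psi|_g^2-(\p_t\psi)^2\ge c>0$. For every small ball $\Omega$ around $z_0$ there are a neighbourhood $\Omega'$ of $z_0$ and a constant $C$, independent of $g$, such that
$$
\norm w_{L^2(\Omega')}\le C\norm w_{H^1(\Omega)}
\Big[\log\Big(1+\frac{\norm w_{H^1(\Omega)}}{\norm{(\p_t^2-\Delta_g)w}_{L^2(\Omega)}}\Big)\Big]^{-1/2}
$$
for all $w\in H^2(\Omega)$ that vanish where $\psi>0$.
\end{theoremB}

\begin{lemma}\label{lemuc}
In a Lipschitz medium, let $w$ be a wave on $(-r,r)$ that is flat at $q\in M$. Then $w(0)=0$ on $B(q,r)$.
\end{lemma}

\begin{proof}
By Theorem A, after reflection if $q\in\p M$, the wave vanishes near $(-r,r)\times\{q\}$.

In the interior, $w$ has unique continuation across smooth timelike hypersurfaces. To see this, add a variable $x^{n+1}$ on which $w$ does not depend. Then $w$ solves the wave equation of the Lipschitz metric $g+\varrho^2(dx^{n+1})^2$. The mollifications $g_k$ of this metric converge uniformly, and their first derivatives converge boundedly almost everywhere. As $w\in H^2_{loc}$, we get $(\p_t^2-\Delta_{g_k})w\to0$ in $L^2_{loc}$. Theorem B gives the claim.

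Let $\tilde g$ be a smooth metric with $g\le\tilde g\le(1+\eta)g$. Hypersurfaces that are timelike for $\tilde g$ are timelike for $g$. The Holmgren--John sweeping argument uses only local unique continuation across such hypersurfaces, see the proof of \cite[Theorem 3.16]{KKL}. It gives the following: if $w=0$ near $[-s,s]\times\{x\}$, and an interior path of $\tilde g$-length less than $s$ joins $x$ to $x'$, then $w=0$ near $(0,x')$. The distance between interior points is the infimum of the lengths of interior paths. We conclude by taking $s$ close to $r$, then $x$ close to $q$ and $\eta$ small.
\end{proof}

\begin{lemma}\label{lemdensity}
In a Lipschitz medium, let $S$ be the interior or the boundary, and let $q$ be a density point of $E\subset S$ relative to $S$. A wave that vanishes on $I\times E$ is flat at $q$.
\end{lemma}

\begin{proof}
Let $\norm\cdot_s$ be the $L^2$ norm on the coordinate ball, or half-ball, of radius $s$ around $q$. We claim that for each $\delta>0$ there is $C_\delta$ such that, for small $s$,
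\begin{equation}\label{doubling}
\norm v_s\le\delta\norm v_{2s}+C_\delta s^2\norm{v'}_{2s}
\end{equation}
whenever $v$ is a weak Neumann solution of $\Delta v=v'$ that vanishes on $E$.

Otherwise, rescaling along a sequence $s\to0$ gives solutions with
$$
1=\norm{v_k}_1>\delta\norm{v_k}_2+k\norm{v_k'}_2.
$$
By Caccioppoli's inequality they are bounded in $H^1$ on the ball of radius $3/2$. A subsequence converges there weakly in $H^1$ and strongly in $L^2$, and its boundary traces converge in $L^2$. The limit solves a homogeneous elliptic equation with constant coefficients, with the Neumann condition in the boundary case. It vanishes on the rescaled $S$ because $q$ is a density point. Hence it is zero; in the boundary case we use that its Cauchy data vanish. This contradicts $\norm{v_k}_1=1$ and proves \eqref{doubling}.

Let $m_j(s)$ be the supremum of $\norm{\p_t^{2j}w(t)}_s$ over a compact subinterval of $I$. Then
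$$
m_j(s)\le\delta\,m_j(2s)+C_\delta s^2m_{j+1}(2s).
$$
If all $m_j$ are $O(s^k)$, iteration with $\delta=2^{-k-3}$ shows that all $m_j$ are $O(s^{k+2})$. Induction from $k=0$ finishes the proof.
\end{proof}

The next lemma provides distance coordinates without using uniqueness of geodesics. Take coordinates centred at $q\in M$ in which $g(q)$ is Euclidean and $M$ corresponds locally to $Z$, where $Z$ is $\R^n$ or a closed half-space. Let $y_0^\e,\dots,y_m^\e\in M$ satisfy $y_k^\e/\e\to v_k$ along a sequence $\e\to0$, and put
$$
\Phi^\e(z)=(d(z,y_k^\e))_{k=0}^m,\qquad \Phi^0(z)=(|z-v_k|)_{k=0}^m.
$$

\begin{lemma}\label{lemcoord}
Assume that $\Phi^0$ is injective on $Z$. Let $z_0\in Z$ be such that the vectors $z_0-v_k$ are nonzero and span $\R^n$. If $\delta>0$ is small enough, then for all small $\e$ the map $\Phi^\e$ is injective on
\begin{equation}\label{cell}
\{z\in M:\ |\Phi^\e(z)-\e\Phi^0(z_0)|<\e\delta\},
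\end{equation}
and this open set contains $\e z_0$.
\end{lemma}

\begin{proof}
Let $y\ne z$ be close to $q$. On a shortest path from $y$ to $z$, let $a(s)$ be the point at distance $s$ from $z$. The metric is Lipschitz and $Z$ is convex, so in the norm of $g(z)$ we have
$$
|a(s)-a(s/2)|,\ |a(s/2)-z|\le\tfrac s2(1+Cs),\qquad |a(s)-z|\ge s(1-Cs).
$$
The parallelogram law gives
$$
\Big|\frac{z-a(s/2)}{s/2}-\frac{z-a(s)}s\Big|\le Cs^{1/2}.
$$
Along $s=2^{-j}d(y,z)$ these quotients therefore converge to a $g(z)$-unit vector $\tau$, which is within $Cd(y,z)^{1/2}$ of $(z-y)/d(y,z)$. If $z$ is an interior point at which $d(\cdot,y)$ is differentiable, then its differential has norm at most one and equals one on $\tau$. Thus its gradient is $\tau$. It follows that, almost everywhere,
\begin{equation}\label{gradient}
\p_zd(z,y)=\frac{z-y}{|z-y|}+o(1)\quad\text{as }y,z\to q.
\end{equation}

The maps $\e^{-1}\Phi^\e(\e\,\cdot)$ converge locally uniformly to the proper injective map $\Phi^0$, and \eqref{cell} lies within distance $C\e$ of $q$. So, given $\eta>0$, for small $\delta$ and $\e$ the set \eqref{cell} contains $\e z_0$ and lies in the convex set $\{z\in Z:|z-\e z_0|<\e\eta\}$. If $\eta$ is small, \eqref{gradient} shows that on this convex set $\Phi^\e$ differs from the injective linear map $d\Phi^0(z_0)$ by a map with small Lipschitz constant. Hence $\Phi^\e$ is injective there.
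\end{proof}

Now let the medium be smooth and let $q\in S$. In the boundary case we extend the coordinates of $S$ to boundary normal coordinates $(x',x^n)$. Let $\Delta_0$ be the Laplacian of the constant metric $g(q)$. We call a homogeneous polynomial \emph{admissible} if $q$ is interior, or if $q\in\p M$ and the polynomial is even in $x^n$.

\begin{lemma}\label{lemjets}
\textup{(a)} Let $u\in\D$. Then $u=O(|x|^k)$ if and only if $\Delta^ju|_S=O(|x|^{k-2j})$ whenever $2j\le k$. In that case the Taylor term of $u$ of degree $k$ is the unique admissible $P$ of degree $k$ such that $\Delta_0^jP|_S$ is the term of degree $k-2j$ in $\Delta^ju|_S$ for all these $j$.

\textup{(b)} Every nonzero admissible polynomial is the leading Taylor term of some $u\in\D$ supported arbitrarily close to $q$.
\end{lemma}

\begin{proof}
Only the boundary case needs an argument. Let $P$ be the leading term of $u$, of degree $m$. The term of degree $m-2j$ in $\Delta^ju$ is $\Delta_0^jP$. Since $\p_n\Delta^ju=0$ on $x^n=0$ for all $j$, the same holds for $\p_n\Delta_0^jP$. By induction the odd normal derivatives of $P$ vanish on $x^n=0$, so $P$ is admissible. The same induction for even derivatives shows that an admissible $P$ is determined by the restrictions $\Delta_0^jP|_S$. This gives (a).

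For (b), prescribe the even normal derivatives of $u$ on $\p M$ to be those of $P$, multiplied by a cutoff near $q$. The conditions $\p_n\Delta^ju=0$ determine the odd ones recursively. Borel's lemma gives $u\in\D$ with these derivatives and small support. Its leading term is even in $x^n$, and the even part of its Taylor series is $P$. So the leading term is $P$.
\end{proof}

We turn to the Boundary Control step. In the setting of Theorem \ref{thm1} we write $B_i=B(p_i,T)$, and $\D_i^T$ denotes the elements of $\D_i$ with compact support in $B_i$.

\begin{proposition}\label{propU}
Under the hypotheses of Theorem \ref{thm1} there is a unitary map $U:L^2(B_1)\to L^2(B_2)$ such that
\begin{enumerate}
\item[(i)] $UL^2(B(p_1,r))=L^2(B(p_2,r))$ for $r<T$;
\item[(ii)] $UC_1(t)=C_2(t)U$ on $L^2(B(p_1,r))$ if $r+|t|<T$;
\item[(iii)] $U\D_1^T=\D_2^T$ and $U\Delta_1=\Delta_2U$ on $\D_1^T$;
\item[(iv)] for $u\in\D_1^T$, the functions $u|_{S_1}$ and $Uu|_{S_2}$ have the same Taylor series at $0$.
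\end{enumerate}
Under the hypotheses of Theorem \ref{thm2} there is a unitary map $U:L^2(M_1)\to L^2(M_2)$ such that $UA_1=A_2U$ and
\begin{equation}\label{values}
(Uu)(\phi(y))=u(y),\qquad u\in\D_1,\quad y\in E_1.
\end{equation}
\end{proposition}

\begin{proof}
A \emph{sensor} $\ell$ is a functional $u\mapsto\p^\alpha(u|_S)(0)$ in the first case, and evaluation at a point of $E$ in the second. The sensors of the two media are matched by $\alpha$ or by $\phi$. In the second case we take $T=\infty$.

Define $W(f,\ell)\in L^2(M)$ by $\pair{W(f,\ell),u}=\ell(K_fu)$. Since $K_fK_{f'}=K_{f*f'}$, we have the following form of the Blagove\v s\v censki\u\i\ identity:
\begin{equation}\label{blago}
\pair{W(f,\ell),W(f',\ell')}=\ell_x\ell'_yK_{f*f'}(x,y).
\end{equation}
Let $\mathcal H(r)$ be the closed span of the $W(f,\ell)$ with $f\in\F_r$. For $f,f'\in\F_T$ the right-hand side of \eqref{blago} is the same in both media. Hence $W_1(f,\ell)\mapsto W_2(f,\ell)$ extends to a unitary map $U:\mathcal H_1(T)\to\mathcal H_2(T)$ that takes each $\mathcal H_1(r)$ onto $\mathcal H_2(r)$.

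We have $C(t)W(f,\ell)=W(f_t,\ell)$, where $f_t=\frac12(f(\cdot+t)+f(\cdot-t))$. Thus $UC_1(t)=C_2(t)U$ on $\mathcal H_1(r)$ when $r+|t|<T$. A function $u$ lies in $D(A)$ exactly when $2t^{-2}(u-C(t)u)$ converges as $t\to0$, and the limit is $Au$. Therefore, for $r<T$, the map $U$ takes $\D_1\cap\mathcal H_1(r)$ onto $\D_2\cap\mathcal H_2(r)$ and intertwines the Laplacians there. If $T=\infty$, this also holds for $r=\infty$. Letting $f\to\delta$ in $\ell(K_fUu)=\ell(K_fu)$ gives $\ell(Uu)=\ell(u)$ for these $u$.

It remains to identify $\mathcal H(r)$. Let $u\perp\mathcal H(r)$ and $f\in\F_\eta$, and put $w(t)=C(t)K_fu$. For $|t|<r-\eta$, every sensor annihilates $w(t)$, and hence also $\Delta^jw(t)=\p_t^{2j}w(t)$.

In the first case $w$ is flat at $p$ by Lemma \ref{lemjets}(a). Lemma \ref{lemuc} gives $K_fu=0$ on $B(p,r-\eta)$, and so $u=0$ on $B(p,r)$. Conversely, a function vanishing on $B(p,r)$ is orthogonal to $\mathcal H(r)$ by finite speed of propagation. Thus $\mathcal H(r)=L^2(B(p,r))$.

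In the second case Lemmas \ref{lemdensity} and \ref{lemuc}, applied at a density point of $E$, give $\mathcal H(\infty)=L^2(M)$.
\end{proof}

In the first case we have, in particular,
$$
\int_{B(p,r)}u^2\,dV_g=\sup_{w\in\mathcal H(r)}\big(2\pair{u,w}-\norm w^2\big).
$$
For $u=1$ this is the volume that is computed in \cite{KLO} by regularization. The next proposition is analogous to the differentiation of that volume.

\begin{proposition}\label{proplocal}
Let $U$ satisfy \textup{(i)--(iii)}. Let $q_i\in B_i$ be both interior points or both boundary points, with coordinates as in Lemma \ref{lemjets}. Suppose that for every $u\in\D_1^T$ the functions $u$ and $Uu$, restricted to the boundary in the second case, have the same Taylor series at $0$. Then there is an isometry $\psi:G_1\to G_2$ between nonempty open sets $G_i\subset B_i\setminus\p M_i$ such that
\begin{equation}\label{localU}
(Uu)\circ\psi=u\quad\text{on }G_1,\qquad u\in L^2(B_1).
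\end{equation}
If the $q_i$ are interior points, then $G_i$ can be taken to be a ball around $q_i$.
\end{proposition}

\begin{proof}
Write $r_i=d(q_i,\cdot)$.

\emph{Step 1: $U$ preserves small balls around $q_i$.}
Choose $T'<T$ and $r_0<T-T'$ with $B(q_i,r_0)\subset B(p_i,T')$. Let $r\le r_0$, and let $u$ be smooth and compactly supported in the interior part of $B(p_1,T')\cap\{r_1>r\}$. For $|t|<r$, the function $C_1(t)u$ lies in $\D_1^T$ and vanishes near $q_1$. By (ii), (iii) and Lemma \ref{lemjets}(a), the wave $C_2(t)Uu$ is flat at $q_2$. Hence $Uu=0$ on $B(q_2,r)$ by Lemma \ref{lemuc}.

Such $u$ are dense in the orthogonal complement of $L^2(B(q_1,r))$ in $L^2(B(p_1,T'))$, since metric spheres have measure zero. Using (i) and the same argument for $U^{-1}$, we get $UL^2(B(q_1,r))=L^2(B(q_2,r))$. Consequently
\begin{equation}\label{mult}
U\chi(r_1)=\chi(r_2)U
\end{equation}
for bounded Borel functions $\chi$ that vanish on $[r_0,\infty)$.

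\emph{Step 2: $U$ preserves leading terms.}
Let $\xi\ne0$ be an admissible linear form, and let $u\in\D_1^T$ have leading term $\xi$. Then so does $Uu$. By \eqref{mult}, the integrals of $u^2$ over $B(q_1,r)$ and of $(Uu)^2$ over $B(q_2,r)$ agree. As $r\to0$ they are asymptotic to $c|\xi|^2_{g_i(q_i)}r^{n+2}$, with the same $c>0$. Hence $g_1(q_1)=g_2(q_2)$ in our coordinates. By Lemma \ref{lemjets}(a), the functions $u$ and $Uu$ now have the same leading term for every $u\in\D_1^T$.

We identify both tangent spaces with $\R^n$ and denote their common norm by $|\cdot|$. Let $\Sigma$ be the unit sphere in the interior case and the closed inward hemisphere in the boundary case.

\emph{Step 3: $U$ acts in the same way on all small spheres.}
Let $\Theta=\Sigma$ in the interior case, and let $\Theta$ be a small open cap around the inward normal in the boundary case. After decreasing $r_0$, the map $(r,\theta)\mapsto\exp_{q_i}(r\theta)$ is a diffeomorphism of $(0,r_0)\times\Theta$ onto an open set $G_i$ in the interior, and $r_i=r$ there. In these coordinates
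$$
dV_{g_i}=J_i^2\,dr\,d\theta,\qquad J_i=r^{(n-1)/2}(1+O(r)).
$$
Let $V_ia=a/J_i$, extended by zero. This is an isometric embedding of $L^2((0,r_0)\times\Theta)$ into $L^2(B_i)$. The contraction $Q=V_2^*UV_1$ commutes with functions of $r$ by \eqref{mult}.

Let $a,b$ be smooth and compactly supported in $(0,r_0)\times\Theta$. Since $\Delta_ir_i=2\p_rJ_i/J_i$, we have $[\Delta_i,r_i]V_ia=2V_i\p_ra$. Property (iii), equation \eqref{mult} and the symmetry of $\Delta_2$ give
$$
\pair{U[\Delta_1,r_1]V_1a,V_2b}=-\pair{UV_1a,[\Delta_2,r_2]V_2b},
$$
that is,
\begin{equation}\label{radial}
\pair{Q\p_ra,b}+\pair{Qa,\p_rb}=0.
\end{equation}
For $\alpha,\beta\in C_0^\infty(\Theta)$, the operator $\chi\mapsto\pair{Q(\chi\otimes\alpha),\beta}_{L^2(\Theta)}$ on $L^2(0,r_0)$ commutes with multiplications. It is therefore multiplication by a bounded function, and \eqref{radial} says that the derivative of this function is zero. Thus $Q=I\otimes Q_0$ for a contraction $Q_0$ on $L^2(\Theta)$.

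\emph{Step 4: $Q_0$ is the identity.}
Let $\chi_\e=\e^{-1/2}1_{(\e,2\e)}$, and for $\alpha\in C(\Sigma)$ put
$$
e_i^\e(\alpha)=\chi_\e(r_i)\,r_i^{-(n-1)/2}\,\alpha(x/|x|).
$$
Since $r_i/|x|\to1$ as $x\to0$, we have $\norm{e_i^\e(\alpha)}\to\norm\alpha_{L^2(\Sigma)}$ as $\e\to0$. We claim that
\begin{equation}\label{centre}
Ue_1^\e(\alpha)-e_2^\e(\alpha)\to0\quad\text{in }L^2.
\end{equation}
First let $\alpha=P|_\Sigma$, with $P$ admissible of degree $k$. By Lemma \ref{lemjets}(b) and Step 2, there is $u\in\D_1^T$ such that $u$ and $Uu$ both have leading term $P$. Applying \eqref{mult} to $u$ with $\chi(r)=\chi_\e(r)r^{-k-(n-1)/2}$ gives \eqref{centre}. Such $\alpha$ span a dense subspace of $C(\Sigma)$ by the Stone--Weierstrass theorem, so \eqref{centre} holds in general.

For $\alpha\in C_0^\infty(\Theta)$ we have $e_i^\e(\alpha)-V_i(\chi_\e\otimes\alpha)\to0$ in $L^2$, because $\exp_{q_i}(r\theta)=r\theta+O(r^2)$. Hence, for $\alpha,\beta\in C_0^\infty(\Theta)$,
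$$
\pair{Q_0\alpha,\beta}=\lim_{\e\to0}\pair{Ue_1^\e(\alpha),e_2^\e(\beta)}=\pair{\alpha,\beta}.
$$

We have shown that $V_2^*UV_1=I$. As $UV_1$ and $V_2$ are isometric embeddings, this forces $UV_1=V_2$. By (iii), the differential operators $J_i\Delta_iJ_i^{-1}$ then coincide on $(0,r_0)\times\Theta$. Their principal symbols show that $\psi=\exp_{q_2}\circ\exp_{q_1}^{-1}$ is an isometry of $G_1$ onto $G_2$. In particular $J_1=J_2$, and the identity $V_2^*U=V_1^*$ is \eqref{localU}. In the interior case $\psi$ is smooth at $q_1$, so the centres may be added to $G_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $U$ be as in Proposition \ref{propU}, and write $B_i^\circ=B_i\setminus\p M_i$. We say that $x_1\in B_1^\circ$ and $x_2\in B_2^\circ$ \emph{match} if there is a linear isometry $\iota:T_{x_1}M_1\to T_{x_2}M_2$ such that $u\circ\exp_{x_1}$ and $(Uu)\circ\exp_{x_2}\circ\,\iota$ have the same Taylor series at $0$ for all $u\in\D_1^T$.

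Since $\D_i^T\supset C_0^\infty(B_i^\circ)$, each point matches at most one point. Applying (i) to bump functions at $x_1$ and at $x_2$ shows that matching points satisfy
\begin{equation}\label{radius}
d(p_1,x_1)=d(p_2,x_2).
\end{equation}
Let $F\subset B_1^\circ$ be the set of points that have a match. It is nonempty by (iv) and Proposition \ref{proplocal} at $p_i$. It is open by Proposition \ref{proplocal} in normal coordinates at a matching pair.

To see that $F$ is closed in $B_1^\circ$, let $x_1^k\in F$ converge to $x_1\in B_1^\circ$. By \eqref{radius}, a subsequence of the matching points converges to some $x_2\in B_2$, and the linear isometries converge to some $\iota$. Then
$$
du(x_1)=d(Uu)(x_2)\circ\iota,\qquad u\in\D_1^T.
$$
The left-hand side is an arbitrary covector. If $x_2$ were a boundary point, the Neumann condition would confine the right-hand side to a hyperplane. So $x_2$ is interior. All Taylor coefficients now pass to the limit, and $x_1\in F$.

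As $B_1^\circ$ is connected, $F=B_1^\circ$. By symmetry, matching is a bijection $\Psi:B_1^\circ\to B_2^\circ$, and it is a Riemannian isometry by Proposition \ref{proplocal}. By completeness and \eqref{radius}, it extends to a homeomorphism $B_1\to B_2$ taking $p_1$ to $p_2$. The extension preserves lengths, so it maps geodesics normal to $\p M_1$ to geodesics normal to $\p M_2$. Hence it is smooth in boundary normal coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $U$ be as in Proposition \ref{propU}. Let $\mathcal R$ be the set of pairs $(z_1,z_2)\in M_1\times M_2$ such that
$$
UL^2(B(z_1,r))=L^2(B(z_2,r))\quad\text{for all }r>0.
$$
This set is closed. The spaces $L^2(B(z,r))$ and $L^2(B(z',r'))$ are orthogonal exactly when $r+r'\le d(z,z')$. Hence $\mathcal R$ is the graph of a distance preserving bijection $\Psi:F_1\to F_2$, and the sets $F_i\subset M_i$ are closed by completeness.

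\emph{Step 1: a criterion for $(z_1,z_2)\in\mathcal R$.}
Suppose that for each $\eta>0$ there is a subset $Z_\eta$ of the interior or of the boundary of $M_2$ with two properties. First, it has a density point within distance $\eta$ of $z_2$. Second, $Uu=0$ on $Z_\eta$ whenever $u\in\D_1$ vanishes on $B(z_1,\eta)$. Suppose also the same with the media interchanged. Then $(z_1,z_2)\in\mathcal R$.

Indeed, let $u\in L^2(M_1)$ vanish on $B(z_1,r)$, and let $f\in\F_\eta$. For $|t|<r-2\eta$, the wave $C_1(t)K_fu$ vanishes on $B(z_1,\eta)$, so $C_2(t)K_fUu$ vanishes on $Z_\eta$. Lemmas \ref{lemdensity} and \ref{lemuc} give $K_fUu=0$ on $B(z_2,r-3\eta)$. Letting $f\to\delta$ and $\eta\to0$, we get $Uu=0$ on $B(z_2,r)$. The converse follows by symmetry.

Let $E'$ consist of the density points $y\in E_1$ of $E_1$ for which $\phi(y)$ is a density point of $E_2$. It has full measure in $E_1$. By \eqref{values} and the criterion, $E'\subset F_1$ and $\Psi=\phi$ on $E'$.

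\emph{Step 2: distance coordinates give new points of $F_1$.}
Let $y_0,\dots,y_m\in F_1$, and put
$$
\Phi_1=(d(\cdot,y_k))_{k=0}^m,\qquad \Phi_2=(d(\cdot,\Psi(y_k)))_{k=0}^m.
$$
Suppose that $O\subset\R^{m+1}$ is open and that $\Phi_i$ is injective on $\Phi_i^{-1}(O)$ for both $i$. We claim that $\Phi_1^{-1}(O)\subset F_1$.

The Borel sets $O'$ for which $U1_{O'}(\Phi_1)=1_{O'}(\Phi_2)U$ form a $\sigma$-algebra. It contains the sets $\{\xi:\xi_k<r\}$, and hence all Borel sets. Let $z_1\in\Phi_1^{-1}(O)$, and let $O'$ be a ball shrinking to $\Phi_1(z_1)$. The open sets $\Phi_1^{-1}(O')$ are nonempty, and hence so are the sets $\Phi_2^{-1}(O')$. Since the $\Phi_i$ are proper and injective over $O$, these sets shrink to $z_1$ and to a single point $z_2$, respectively. Step 1 applies with these sets and gives $(z_1,z_2)\in\mathcal R$.

\emph{Step 3: $F_i=M_i$.}
We apply Lemma \ref{lemcoord} at a point $q\in F_1$ with points $y_k^\e\in F_1$, and also at their images under $\Psi$. As $\Psi$ preserves distances, along a subsequence the two limit configurations $(0,v_0,\dots,v_m)$ exist and are congruent. There are two cases.

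(a) Let $q$ be an interior point. Assume that it is a density point of $F_1$, or that it lies on the boundary of a coordinate ball contained in $F_1$. Then every vector in some open half-space is a limit of points $y^\e/\e$ with $y^\e\in F_1$. Choose nonzero affinely independent limits $v_0,\dots,v_n$, and take $z_0=0$ in both media. Lemma \ref{lemcoord} and Step 2 show that $F_1$ contains a neighbourhood of $q$.

(b) Let $S_i=\p M_i$ and $q\in E'$. Choose $y_0^\e=q$, and choose $y_1^\e,\dots,y_{n-1}^\e\in E'$ so that $v_1,\dots,v_{n-1}$ is an orthonormal basis of the boundary hyperplane. The image configuration has the same form, because $\Psi(E')\subset\p M_2$. In both media $\Phi^0$ is injective on the half-space, and we take $z_0$ to be the inward unit normal. Lemma \ref{lemcoord} and Step 2 show that $F_1$ contains a nonempty open set.

So, for either choice of $S_i$, the largest open subset $G$ of $M_1\setminus\p M_1$ contained in $F_1$ is nonempty. Suppose that $G\ne M_1\setminus\p M_1$. By connectedness, some coordinate ball in $G$ then has a point $q\notin G\cup\p M_1$ on its boundary. This contradicts (a). Since $F_1$ is closed, $F_1=M_1$. By symmetry, $F_2=M_2$.

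\emph{Step 4: the measure.}
The isometry $\Psi$ preserves null sets. We have $U1_Z=1_{\Psi(Z)}U$ for balls $Z$, and so for all Borel sets. Therefore there is a measurable function $k$ with
$$
U^{-1}v=k\cdot(v\circ\Psi),\qquad v\in L^2(M_2).
$$
Since $UA_1=A_2U$, the map $U$ preserves $H^1$ and the form $\mathcal E$. Let $v$ be smooth, compactly supported, and equal to one on an open set $N\subset M_2$. Then $U^{-1}v=k$ on $\Psi^{-1}(N)$. For $u\in H^1(M_1)$ supported in that set,
$$
\mathcal E_1(U^{-1}v,u)=\mathcal E_2(v,Uu)=0.
$$
Thus $k$ is a time-independent wave, and in particular it is continuous.

For $u\in\D_1$ we now have $u=k\cdot(Uu)\circ\Psi$ everywhere. Taking $u$ to be a heat kernel, which is positive, and using \eqref{values}, we get $k=1$ on $E'$. Lemmas \ref{lemdensity} and \ref{lemuc}, applied to $k-1$, give $k\equiv1$. As $U$ is unitary, $\Psi_*\mu_1=\mu_2$. Finally $\D_2$ separates points, so \eqref{values} gives $\Psi=\phi$ on all of $E_1$.
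\end{proof}

\section{Examples}\label{examples}

\subsection{Finitely many Taylor coefficients}

The following construction starts from Milnor's isospectral tori \cite{Mil}.

\begin{proposition}
For every even $m\ge2$ there are two non-isometric flat tori of dimension $16m$ whose heat kernels have the same derivatives of order less than $m$ at $(0,0)$, for all $t>0$.
\end{proposition}

\begin{proof}
Let $D_8$ be the lattice of integer vectors in $\R^8$ with even coordinate sum. The group $D_8^*/D_8\cong\mathbb Z_2^2$ has classes $0,v,s,s'$, with minimal squared lengths $0,1,2,2$. Define four subsets of $\R^8\times\R^8$ by listing pairs of classes:
$$
L_0=\{00,ss\},\quad L_1=\{s0,0s\},\quad L_2=\{vv,s's'\},\quad L_3=\{s'v,vs'\}.
$$
These are cosets of the lattice $L_0$, and $L_1+L_2=L_3$. The lattices $L_0\cup L_1=E_8\oplus E_8$ and $L_0\cup L_2=D_{16}^+$ have equally many vectors of each length \cite{Mil}. Hence so do $L_1$ and $L_2$.

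A word $i_1\dots i_m$ will denote the set $L_{i_1}\times\dots\times L_{i_m}$. Let $\Gamma_0$ be the union of the words in the letters $0,3$ with an even number of 3's. Let $\Gamma_+$, respectively $\Gamma_-$, be the union of $\Gamma_0$ and the words in the letters $1,2$ with an even, respectively odd, number of 2's. Both are lattices. Put
$$
\vartheta_i(t,z)=(4\pi t)^{-8}\sum_{\gamma\in L_i}e^{-|z+\gamma|^2/4t}.
$$
The heat kernels of $\R^{16m}/\Gamma_\pm$ satisfy
$$
H_+(t,x,y)-H_-(t,x,y)=\prod_{k=1}^m(\vartheta_1-\vartheta_2)(t,x_k-y_k),
$$
where $x_k,y_k\in\R^{16}$. Each factor vanishes at $x=y=0$, which gives the claim about derivatives.

Vectors of $\Gamma_\pm$ outside $D_8^{2m}$ have squared length at least $4$. So the vectors of squared length $2$ form the root system $D_8^{2m}$, and a congruence of $\Gamma_+$ onto $\Gamma_-$ would permute the $2m$ summands $D_8$. It would therefore preserve the number of components of a vector that lie outside $D_8$. This number has the parity of the number of 1's in the word. It is always even in $\Gamma_+$ and is sometimes odd in $\Gamma_-$. Thus the tori are not isometric.
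\end{proof}

The dimension grows with the order in this example. We do not know whether, for $T=\infty$, a finite order depending on $n$ could suffice.

\subsection{H\"older continuous media}

As in the Calder\'on problem \cite{DKN}, a failure of unique continuation produces non-uniqueness.

\begin{proposition}
For $n=3$ and every $\alpha<1$, Theorem \ref{thm2} is false if $g$ and $\varrho$ are only assumed to be locally $C^\alpha$, even for open sets $E_i$.
\end{proposition}

\begin{proof}
By Mandache \cite{Man}, there are a uniformly positive symmetric $C^\alpha$ matrix $\gamma$ on $\R^3$ and a nonzero smooth solution of $\operatorname{div}(\gamma\nabla w)=0$ that vanishes on a half-space. Let $M$ be an open ball on which $w$ is not identically zero but vanishes on an open subset $E$. Choose a small real $c$ so that $h=1+cw$ is positive on $\overline M$ and exceeds one somewhere in $M$.

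Let $\kappa>0$ be smooth on $M$ and comparable to the Euclidean distance to the boundary sphere. Put
$$
g=\kappa^{-2}\gamma^{-1},\qquad\mu_1=\kappa^{-2}dx,\qquad\mu_2=h^2\mu_1.
$$
The metric is complete, and $\mathcal E_1(u,u)=\int\gamma\nabla u\cdot\nabla u\,dx$. Since $\operatorname{div}(\gamma\nabla h)=0$, we have $\mathcal E_1(hu,hu)=\mathcal E_2(u,u)$ for $u\in C_0^\infty(M)$. These functions form a core for both forms, by completeness. Hence
$$
H_2(t,x,y)=\frac{H_1(t,x,y)}{h(x)h(y)},
$$
and the heat kernels agree on $E\times E$.

The densities are $\varrho_1=\kappa\sqrt{\det\gamma}$ and $\varrho_2=h^2\varrho_1$. We can choose $\kappa$ so that $\varrho_1$ attains its maximum at a point where $h>1$. Then $\max\varrho_2>\max\varrho_1$, so no isometry carries $\mu_1$ to $\mu_2$.
\end{proof}

These two media are non-compact and differ only in their densities. The example does not decide whether a H\"older metric with $\varrho=1$ is determined by the data.

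\end{document}
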